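\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[centering]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\lm}{\mathcal L}
\newcommand{\hs}{\mathcal H}
\newcommand{\hc}{\mathcal H_\infty}
\newcommand{\cm}{\mathcal M}
\newcommand{\ca}{\mathcal A}
\newcommand{\cd}{\mathcal D}
\newcommand{\ck}{\mathcal K}
\newcommand{\cn}{\mathcal N}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title[Weighted and multiplicative approximation on manifolds]{Dichotomy laws for the Hausdorff measure of weighted and multiplicatively approximable points on manifolds}
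\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J83, 11J13, 11K60}
\keywords{nondegenerate manifolds, weighted approximation, multiplicative approximation, Hausdorff measure, Hausdorff content.}

\begin{abstract}
We prove weighted and multiplicative versions of Jarn\'ik's theorem on every smooth nondegenerate submanifold of $\R^n$. If the manifold has dimension $d$ and $d-1/4<s<d$, then the Hausdorff $s$-measure of the set of approximable points is zero or infinite according as an explicit series converges or diverges. The range of $s$ does not depend on $n$, on the weights or on the order of nondegeneracy. For curved hypersurfaces we obtain the weighted law for all $0<s<d$, under a natural lower bound on the largest approximating function.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

Metric Diophantine approximation measures the set of points that lie close to infinitely many rational points. Call $\psi:\N\to(0,1]$ an \emph{approximating function} if it is non-increasing. For an $n$-tuple $\Psi=(\psi_1,\dots,\psi_n)$ of such functions, and for a single one $\psi$, put
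\begin{align*}
W(\Psi)&=\{y\in\R^n:\|qy_i\|<\psi_i(q)\ (1\le i\le n)\text{ for infinitely many }q\in\N\},\\
W^\times(\psi)&=\{y\in\R^n:\|qy_1\|\cdots\|qy_n\|<\psi(q)\text{ for infinitely many }q\in\N\},
\end{align*}
where $\|\cdot\|$ is the distance to $\Z$. The model for our results is the following classical theorem, in which $\hs^s$ denotes Hausdorff $s$-measure.

\begin{thm}[Jarn\'ik \cite{Ja31}]\label{t:jarnik}
Let $0<s<n$, let $\psi$ be an approximating function and let $U\subset\R^n$ be open and non-empty. Then
\[\hs^s\big(U\cap W(\psi,\dots,\psi)\big)=\begin{cases}
0&\text{if $\sum_{q}q^n(\psi(q)/q)^s<\infty$},\\
\infty&\text{if $\sum_{q}q^n(\psi(q)/q)^s=\infty$}.
\end{cases}\]
\end{thm}

With unequal $\psi_i$ the approximating balls become boxes. Rynne \cite{Ry98} found the Hausdorff dimension of $W(\Psi)$ for power functions. He \cite{He24} introduced a method, based on Hausdorff content, that gives Hausdorff measure laws for $\limsup$ sets of boxes in $\beta$-dynamical systems, and in \cite{He25b} he applied it to $W(\Psi)$.

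The problem is much harder when $y$ is confined to a submanifold $\cm$. For equal weights, analogues of Theorem \ref{t:jarnik} are known for planar curves \cite{BDV07,VV06} and for curved hypersurfaces \cite{Be12,Hu20}. For general nondegenerate manifolds the divergence theory is developed in \cite{Be12,BVVZ21}. The convergence part, for $s$ close to $\dim\cm$, is due to Beresnevich and Yang \cite{BY23}; see also Schindler, Srivastava and Technau \cite{SST}.

The weighted and multiplicative problems were taken up by Beresnevich and Velani \cite{BV07}. They computed the Hausdorff dimensions on planar curves and asked for the corresponding theory on all nondegenerate manifolds. The weighted Lebesgue measure problem was recently solved by Beresnevich, Datta and Yang \cite{BDY26}, who also proved the multiplicative convergence theorem for Lebesgue measure. On the Hausdorff side, lower bounds for $\hdim(\cm\cap W(\Psi))$ were proved in \cite{BLW21,AW22} under ordering conditions on the weights, and upper bounds were proved in \cite{Sr24} under a strong curvature condition. To our knowledge, neither the dimension nor the Hausdorff measure of $\cm\cap W(\Psi)$ or of $\cm\cap W^\times(\psi)$ had been determined for a general nondegenerate manifold. These are the questions addressed here.

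We first fix notation. We write $A\ll B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if $A\ll B\ll A$. The maximum norm is $|\cdot|$, so balls are cubes, and $\lm^d$ is Lebesgue measure. A smooth map $f$ from an open subset of $\R^d$ to $\R^n$ is \emph{nondegenerate at $x$} if its partial derivatives of orders $1,\dots,l$ at $x$ span $\R^n$ for some $l$. A smooth submanifold is \emph{nondegenerate} if its local parametrizations are nondegenerate everywhere. Throughout, $\cm\subset\R^n$ has dimension $d\ge1$ and codimension $m=n-d\ge1$.

For $b_1\ge\dots\ge b_k>0$ and $0<t\le k$, the singular value function is
\[\varphi^t(b_1,\dots,b_k)=b_1\cdots b_{\lceil t\rceil-1}\,b_{\lceil t\rceil}^{\,t-\lceil t\rceil+1}.\]
We extend it symmetrically to unordered tuples. It is non-decreasing in each variable. Set
\[\Sigma_s(\Psi)=\sum_{q=1}^\infty q^n\varphi^{s+m}\big(\Psi(q)/q\big).\]
If $s=d-\sigma$ with $0<\sigma<1$, then
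\begin{equation}\label{eq:series}
\Sigma_s(\Psi)=\sum_{q=1}^\infty\psi_1(q)\cdots\psi_n(q)\Big(\frac{q}{\min_i\psi_i(q)}\Big)^{\sigma}.
\end{equation}

\begin{thm}\label{t:weighted}
Let $\cm$ be nondegenerate and let $d-1/4<s<d$. For every $n$-tuple $\Psi$ of approximating functions,
\begin{equation}\label{eq:law}
\hs^s\big(\cm\cap W(\Psi)\big)=\begin{cases}
0&\text{if $\Sigma_s(\Psi)<\infty$},\\
\infty&\text{if $\Sigma_s(\Psi)=\infty$}.
\end{cases}
\end{equation}
The divergence part holds for $d-1/2<s<d$.
\end{thm}

\begin{rem}
Take $\psi_i(q)=q^{-\tau_i}$ with $\tau_i\ge0$. Then
\[\hdim\big(\cm\cap W(\Psi)\big)=d-\frac{\tau_1+\dots+\tau_n-1}{1+\max_i\tau_i}\]
whenever the fraction lies in $(0,1/4]$, and the Hausdorff measure in this dimension is infinite.
\end{rem}

\begin{rem}
The convergence arguments of \cite{BY23,SST} rest on quantitative non-divergence, and the interval of admissible $s$ that they give shrinks as $n$, $d$ and $l$ grow. We use the lattice point estimate of Proposition \ref{p:tangent} instead.

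Some restriction on $s$ is necessary. Take $\cm=\{y_2=y_1^2\}$, $\psi_1(q)=\psi_2(q)=q^{-\tau}$ with $\tau>1$, and $\psi_i=1$ for $i\ge3$. The rational points of the parabola force the dimension to be at least $d-\tau/(1+\tau)$, while $\Sigma_{d-\sigma}(\Psi)$ converges for $\sigma<\min\{1,(2\tau-1)/(1+\tau)\}$. So $1/4$ cannot be replaced by any number above $1/2$. We do not decide the convergence part for $d-1/2<s\le d-1/4$.
\end{rem}

For curved hypersurfaces all values of $s$ can be treated.

\begin{thm}\label{t:hyper}
Let $\cm\subset\R^n$, $n\ge2$, be a smooth hypersurface with nowhere vanishing Gaussian curvature, and suppose that no coordinate direction is tangent to $\cm$. Let $\Psi$ be an $n$-tuple of approximating functions with $\max_i\psi_i(q)\ge q^{-1+\varepsilon}$ for some $\varepsilon>0$ and all large $q$. Then \eqref{eq:law} holds for every $0<s<n-1$.
\end{thm}

\begin{rem}
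The new part of Theorem \ref{t:hyper} is the divergence part; the convergence part follows directly from the counting theorems of \cite{Hu20,VV06}. On any curved hypersurface the tangency assumption holds outside a closed set of dimension at most $n-2$. In particular it can be dropped for planar curves.

The divergence proofs use the main idea of \cite{He24}. One enlarges the short sides of the approximating boxes until their volume equals their original Hausdorff content, and shows that the enlarged $\limsup$ set has full Lebesgue measure. One then cuts the enlarged boxes into balls, in each of which the content of the original box is comparable to the volume of the ball.
\end{rem}

\begin{thm}\label{t:mult}
Let $\cm$ be nondegenerate and let $s=d-\sigma$ with $0<\sigma<1/4$. For every approximating function $\psi$,
\[\hs^s\big(\cm\cap W^\times(\psi)\big)=\begin{cases}
0&\text{if $\sum_q q^{\sigma}\psi(q)^{1-\sigma}<\infty$},\\
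\infty&\text{if $\sum_q q^{\sigma}\psi(q)^{1-\sigma}=\infty$}.
\end{cases}\]
\end{thm}

\begin{rem}
For $\psi(q)=q^{-v}$ and $1<v\le5/3$ we obtain
\[\hdim\big(\cm\cap W^\times(\psi)\big)=d-1+\frac{2}{1+v}.\]
The lower bound is due to Beresnevich and Velani \cite{BV07}, who proved equality for planar curves. We do not treat $v>5/3$.
\end{rem}

Section \ref{s:prelim} collects the results that we quote. The two parts of Theorem \ref{t:weighted} are proved in Sections \ref{s:conv} and \ref{s:div}. Sections \ref{s:hyper} and \ref{s:mult} contain the proofs of Theorems \ref{t:hyper} and \ref{t:mult}.

\section{Preliminaries}\label{s:prelim}

\subsection{Hausdorff measure and content}
The \emph{Hausdorff content} $\hc^s(E)$ is the infimum of $\sum_i(\operatorname{diam}B_i)^s$ over all countable covers of $E$ by balls. It follows from the definition that
\begin{equation}\label{eq:BC}
\sum_k\hc^s(E_k)<\infty\quad\Longrightarrow\quad\hs^s(\limsup E_k)=0.
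\end{equation}
For $z\in\R^d$ and $b\in(0,\infty)^d$, let $R(z,b)=\prod_i(z_i-b_i,z_i+b_i)$. We use the standard estimate (see, for example, \cite[\S2]{He25b})
\begin{equation}\label{eq:box}
\hc^s\big(R(z,b)\big)\asymp\varphi^s(b)\qquad(0<s\le d).
\end{equation}
The next result is the mass transference principle from balls to open sets.

\begin{thm}[{\cite[Corollary 2.6]{He25a}; see also \cite{KR21,Zh21}}]\label{t:MTP}
Let $0<s<d$. Let $B_j$ be balls in a cube $B\subset\R^d$, with radii tending to $0$, such that $\limsup B_j$ has full Lebesgue measure in $B$. If $U_j\subset B_j$ are open sets with $\hc^s(U_j)\gg\lm^d(B_j)$, then $\hs^s(\limsup U_j)=\infty$.
\end{thm}

\begin{lem}[{Slicing Lemma \cite[Lemma 4]{BV06}}]\label{l:slice}
Let $d\ge2$, $0<t<1$, and let $A\subset\R\times\R^{d-1}$ be Borel. If $\hs^t(\{x_1:(x_1,x')\in A\})=\infty$ for a set of $x'$ of positive Lebesgue measure, then $\hs^{d-1+t}(A)=\infty$.
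\end{lem}

\subsection{Lattices and nondegenerate maps}
Let $\Gamma$ be a lattice and let $\ck$ be a symmetric convex body in a Euclidean space $V$. We need three classical facts, with constants depending only on $\dim V$.
\begin{enumerate}[(G1)]
\item For $t\ge1$ we have $\#(\Gamma\cap t\ck)\ll t^{\dim V}\#(\Gamma\cap\ck)$. If $\Gamma\cap\ck$ spans $V$, then $\#(\Gamma\cap\ck)\asymp\vol\ck/\covol\Gamma$.
\item If $\ck'\subset\ck$ is another symmetric convex body and $\Lambda:V\to\R^\mu$ is linear and onto, then $\vol\ck/\vol\ck'\gg\vol\Lambda\ck/\vol\Lambda\ck'$. Indeed, by the Rogers--Shephard inequality and Brunn's theorem, $\vol\ck\asymp c_\Lambda\vol(\Lambda\ck)\vol(\ck\cap\ker\Lambda)$, where $c_\Lambda$ depends only on $\Lambda$.
\item There is a constant $C$ with the following property. If $C$ times the polar body of $\ck$ contains no non-zero point of the dual lattice, then every translate of $\ck$ meets $\Gamma$. This is Mahler's transference theorem \cite{Ca59}.
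\end{enumerate}

For a smooth map $f=(f_1,\dots,f_n)$ and $a=(a_0,\dots,a_n)\in\R^{n+1}$, write
\[F_a=a_0+a_1f_1+\dots+a_nf_n.\]
Let $\nabla^kF$ be the tuple of partial derivatives of $F$ of order $k$. If $f$ is nondegenerate on a neighbourhood of a closed cube $B$, then by compactness there is $l$ such that
\begin{equation}\label{eq:nondeg}
\max_{0\le k\le l}|\nabla^kF_a(x)|\asymp|a|\qquad(x\in B,\ a\in\R^{n+1}).
\end{equation}

The next two theorems are not used in Section \ref{s:conv}.

\begin{thm}[{\cite[Theorem 1.4]{BKM01}, for curves}]\label{t:BKM}
Let $f$ be a smooth curve in $\R^n$, nondegenerate at $x_0$. For every sufficiently small interval $B$ about $x_0$ there are $E,\alpha>0$ with the following property. Let $0<\delta\le1$, $\kappa>0$ and $T_1,\dots,T_n\ge1$ satisfy $\beta:=\delta\kappa T_1\cdots T_n/\max_iT_i\le1$. Then the set of $x\in B$ for which some $a\in\Z^{n+1}$ with $(a_1,\dots,a_n)\ne0$ satisfies
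\[|F_a(x)|<\delta,\qquad|F_a'(x)|<\kappa,\qquad|a_i|<T_i\quad(1\le i\le n)\]
has measure at most $E\max(\delta,\beta)^\alpha$.
\end{thm}

\begin{thm}[{\cite{VV06} for $n=2$, \cite{Hu20} for $n\ge3$}]\label{t:huang}
Let $g$ be a smooth real function with non-zero Hessian determinant at $x_0\in\R^{n-1}$, and let $B$ be a sufficiently small cube about $x_0$. For all $\varepsilon,\delta>0$ and $Q\ge1$,
\[\#\{(q,p)\in\N\times\Z^{n-1}:q\le Q,\ p/q\in B,\ \|qg(p/q)\|<\delta\}\ll_\varepsilon\delta Q^n+Q^{n-1+\varepsilon}.\]
\end{thm}

\section{Proof of Theorem \ref{t:weighted}: Convergence part}\label{s:conv}

In this section $f$ is smooth and nondegenerate on a neighbourhood of a closed cube $B\subset\R^d$, the integer $l$ is as in \eqref{eq:nondeg}, and $Q$ is large. Implied constants may depend on $f$, $B$, $\sigma$ and $\varepsilon$.

As in \cite{BY23,SST}, we separate the points at which a rational hyperplane of small height is nearly tangent to $\cm$. The main task is to cover these points efficiently.

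\subsection{Nearly tangent hyperplanes}
The exponent $1/3$ below is the one in Jarn\'ik's bound $O(\text{area}^{1/3})$ for the number of lattice points on a strictly convex curve.

\begin{prop}\label{p:tangent}
For every $\varepsilon>0$ there is $c>0$ such that the following holds. Let $\Gamma\subset\R^{n+1}$ be a lattice and let $\Pi\subset[-1,1]^{n+1}$ be a symmetric convex body with $P:=\#(\Gamma\cap\Pi)\le Q^{n+1}$. Let $D\ge1$ and $Q^{-1}\le\varrho\le Q^{-1/9}$. Put
\[\ca(x)=\{a\in\Gamma\cap\Pi:|F_a(x)|\le\varrho^2,\ |\nabla F_a(x)|\le\varrho\},\]
\[Z=\Big\{x\in B:\#\ca(x)\ge D,\ \max_{a\in\ca(x)}|a|\ge1/2\Big\}.\]
Then $Z=Z'\cup Z''$, where $\hc^{d-1/3}(Z')\ll Q^{-c}$ and $Z''$ is covered by balls of radius $\varrho$ of total volume $\ll Q^\varepsilon\varrho\,(P/D)^{1/3}$.
\end{prop}

\begin{proof}
Let $J$ be a large integer, to be chosen in terms of $n$, $l$ and $\varepsilon$, and let $K=\lfloor\varrho^{-1/J}\rfloor$. Then $K^{-J}\ge\varrho$ and $K^{-J}\asymp\varrho$. Increasing $\varrho$ enlarges $Z$, so we may assume $\varrho=K^{-J}$. Note that $Q^{1/(9J)}\ll K\le Q^{1/J}$. For $0\le j\le J$, partition $B$ into $K^{jd}$ equal cubes, said to be of generation $j$, so that the partitions are nested. Let $I_j(x)$ be the cube of generation $j$ containing $x$.

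\medskip
\noindent\textbf{Step 1: profiles.} For $x\in Z$ and $0\le k\le l$, let
\[\lambda_k(x)=\max_{a\in\ca(x)}|\nabla^kF_a(x)|,\]
and let $a^{(k)}\in\ca(x)$ attain the maximum. Consider the vectors $a=\sum_km_ka^{(k)}$ with $m_k\in\{0,\dots,l+1\}$. When the other coefficients are fixed, at most one value of $m_k$ gives $|\nabla^kF_a(x)|<\lambda_k(x)/2$. Since $(l+1)/(l+2)<1$, one of these vectors, which we call $a(x)$, satisfies
\begin{equation}\label{eq:dominant}
\lambda_k(x)/2\le|\nabla^kF_{a(x)}(x)|\ll\lambda_k(x)\qquad(0\le k\le l).
\end{equation}

Let $\lambda_k$ be the least power of $2$ that is at least $\max(\lambda_k(x),\varrho^{l+1})$. Call $(\lambda_0,\dots,\lambda_l)$ the \emph{profile} of $x$. By \eqref{eq:nondeg} and the definition of $Z$, we have $\max_k\lambda_k\asymp1$. Put
\[A_j=\max_{0\le k\le l}\lambda_kK^{-jk}\qquad(0\le j\le J),\]
and let $\mu_j$ be the least $k$ attaining this maximum. One may think of $\mu_j$ as the order of vanishing of $F_{a(x)}$ seen at scale $K^{-j}$.

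The sequence $\mu_j$ is non-increasing. Also $\lambda_{\mu_j}\ge A_j\gg K^{-jl}\ge\varrho^l$, so $\lambda_{\mu_j}\asymp\lambda_{\mu_j}(x)$. We have $A_0\asymp1$, $A_J\ll\varrho^2=K^{-2J}$ and $A_{j+1}\ge A_jK^{-\mu_j}$. Since $K$ is large and the $\mu_j$ are integers,
\begin{equation}\label{eq:summu}
\mu_0+\dots+\mu_{J-1}\ge2J.
\end{equation}

\medskip
\noindent\textbf{Step 2: types.} Fix a profile and a large constant $C_0$. For a cube $I$ of generation $j$, let $\ck(I)$ be the set of $a\in C_0\Pi$ such that
\[|\nabla^kF_a(y)|\le C_0A_iK^{ik}\]
for all $0\le k\le l$, all $0\le i\le j$, and all $y$ in the cube of generation $i$ containing $I$. This is a symmetric convex body, and $\ck(I')\subset\ck(I)$ if $I'\subset I$.

Apply Taylor's formula of order $l$ at $x$, and use $K^{-i(l+1)}\ll A_i$ for the remainder. This shows that, for $C_0$ large, $\ck(I)$ contains $\ca(x)$ and $a(x)$ whenever $x\in Z\cap I$ has the given profile.

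Let $V(I)$ be the linear span of $\Gamma\cap\ck(I)$. The \emph{type} of $x\in Z$ consists of its profile, the numbers $v_j=\dim V(I_j(x))$, and the powers of two $P_j$ determined by
\[P_j\le\#\big(\Gamma\cap\ck(I_j(x))\big)<2P_j\qquad(0\le j\le J).\]
The sequences $v_j$ and $P_j$ are non-increasing. We have $P_J>D/2$, and $P_0\ll P$ by (G1). There are $\ll(\log Q)^{l+J+2}$ types.

Fix a type and let $Y$ be the set of points of that type. Call $j$ \emph{regular} if
\[l^2+1\le j<J,\qquad\mu_{j-l^2-1}=\mu_{j+1},\qquad v_j=v_{j+1}.\]
By monotonicity, the number of irregular $j<J$ is at most a constant $C_1$ depending only on $n$ and $l$.

\medskip
\noindent\textbf{Step 3: branching.} Let $j$ be regular, with $\mu:=\mu_j\ge1$. Let $I$ be a cube of generation $j$, and let $b$ be the number of its subcubes of generation $j+1$ that meet $Y$. We claim that
\begin{equation}\label{eq:branch}
b\ll K^{d-1}(P_j/P_{j+1})^{2/(\mu(\mu+1))}.
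\end{equation}
We may suppose that $b/K^{d-1}$ exceeds a large constant.

Choose one point of $Y$ in each of the $b$ subcubes. Fix a finite set of unit vectors on which no non-zero form of degree $\mu$ vanishes identically. By \eqref{eq:dominant}, one vector $e$ of this set satisfies $|\partial_e^\mu F_{a(x)}(x)|\asymp\lambda_\mu$ for $\gg b$ of the chosen points $x$.

Cover $I$ by $O(K^{d-1})$ tubes of width $K^{-j-1}$ parallel to $e$. One tube contains $\gg b/K^{d-1}$ of these points, and each segment of it of length $K^{-j-1}$ contains $O(1)$ of them. Hence we can select points $x_0,\dots,x_\mu$ among them with
\[x_i=x_0+K^{-j-1}\big(t_ie+O(1)\big),\qquad t_0=0,\qquad|t_i|\ll K,\qquad|t_i-t_{i'}|\ge L\quad(i\ne i'),\]
where $L\gg b/K^{d-1}$.

Let $I'=I_{j+1}(x_0)$. Since $v_j=v_{j+1}$, we have $V(I')=V(I)=:V$. Define $\Lambda:V\to\R^\mu$ by
\[\Lambda(a)=\Big(A_{j+1}^{-1}K^{-(j+1)k}\,\partial_e^kF_a(x_0)\Big)_{0\le k<\mu}.\]
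The set $\Lambda(V\cap\ck(I'))$ lies in a ball of radius $O(1)$. The set $\Lambda(V\cap\ck(I))$ contains the vectors $\Lambda(a(x_i))$, $1\le i\le\mu$. We now bound their determinant from below.

Let $S_i$ be the Taylor polynomial of degree $\mu$ of $F_{a(x_i)}$ at $x_i$, and put
\[G_i(t)=A_{j+1}^{-1}S_i(x_0+K^{-j-1}te).\]
Since $\mu_{j+1}=\mu$, the polynomial $w\mapsto A_{j+1}^{-1}S_i(x_i+K^{-j-1}w)$ has bounded coefficients. Substituting $w=(t-t_i)e+O(1)$ gives
\[G_i(t)=c_i(t-t_i)^\mu+\sum_{k<\mu}c_{ik}(t-t_i)^k,\qquad|c_i|\asymp1,\quad|c_{ik}|\ll1.\]
The Wronskian at $t=0$ of $(t-t_1)^\mu,\dots,(t-t_\mu)^\mu$ is a non-zero constant multiple of
\[\Delta=\prod_{0\le i<i'\le\mu}(t_{i'}-t_i).\]
Each $(t-t_i)^k$ is a constant multiple of $\partial_{t_i}^{\mu-k}(t-t_i)^\mu$. By multilinearity, the Wronskian of $G_1,\dots,G_\mu$ at $0$ is therefore a non-zero constant times $c_1\cdots c_\mu\Delta$, plus a bounded linear combination of partial derivatives of $\Delta$ of positive order. Every factor of $\Delta$ has modulus at least $L$, so these derivatives are $O(|\Delta|/L)$. As $L$ is large,
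\begin{equation}\label{eq:wronskian}
\big|\det\big(G_i^{(k)}(0)\big)_{1\le i\le\mu,\,0\le k<\mu}\big|\gg|\Delta|\ge L^{\mu(\mu+1)/2}.
\end{equation}

It remains to compare $F_{a(x_i)}$ with $S_i$. From $\mu_{j-l^2-1}=\mu$ we get $\lambda_kK^{-jk}\le K^{-l^2-1}A_j$ for $\mu<k\le l$. Moreover $K^{-j(l+1)}\ll K^{-j}A_j\le K^{-l^2-1}A_j$. Hence
\[|\nabla^k(F_{a(x_i)}-S_i)(x_0)|\ll K^{jk-l^2-1}A_j\qquad(0\le k<\mu).\]
Since $A_j=K^\mu A_{j+1}$, the entries of $\Lambda(a(x_i))$ differ from $G_i^{(k)}(0)$ by $O(K^{\mu-l^2-1})$. All entries are $O(K^\mu)$, so the two determinants differ by $O(K^{\mu^2-l^2-1})=O(1/K)$. Thus the lower bound in \eqref{eq:wronskian} also holds for the vectors $\Lambda(a(x_i))$. In particular $\Lambda$ is onto, and (G1) and (G2) give
\[\frac{P_j}{P_{j+1}}\asymp\frac{\vol(V\cap\ck(I))}{\vol(V\cap\ck(I'))}\gg L^{\mu(\mu+1)/2}.\]
This proves \eqref{eq:branch}.

\medskip
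\noindent\textbf{Step 4: choice of the covering scale.} Write $P_j/P_{j+1}=K^{\gamma_j}$. Put $\theta_j=0$ if $\mu_j=0$, and otherwise
\[\theta_j=\max\Big(0,\,1-\frac{2\gamma_j}{\mu_j(\mu_j+1)}\Big).\]
Let $\Theta(u)=\sum_{j<u}\theta_j$. By \eqref{eq:branch} and the trivial bound $b\le K^d$, for $0\le u\le J$ the set $Y$ meets
\begin{equation}\label{eq:cubes}
\ll K^{du-\Theta(u)+C_1}
\end{equation}
cubes of generation $u$.

\noindent\textbf{Case 1:} $\Theta(u)\ge u/3+C_1+1$ for some $u\le J$. Covering $Y$ by cubes of generation $u$ gives $\hc^{d-1/3}(Y)\ll K^{-1}$. Let $Z'$ be the union of all such $Y$. Then $\hc^{d-1/3}(Z')\ll Q^{-1/(10J)}$.

\noindent\textbf{Case 2:} $\Theta(u)<u/3+C_1+1$ for all $u\le J$. Let $u_k=\#\{j<J:\mu_j\ge k\}$. Since $\mu_j$ is non-increasing,
\[\sum_{j<J}\gamma_j\ge\sum_{j<J}(1-\theta_j)\frac{\mu_j(\mu_j+1)}2=\sum_{k=1}^lk\big(u_k-\Theta(u_k)\big).\]
For $k=1,2$ we use $\Theta(u_k)\le\Theta(J)$. For $k\ge3$ the summand is at least $2u_k-k(C_1+1)$. Now $\sum_{k\ge1}u_k\ge2J$ by \eqref{eq:summu}, and $u_1\le J$. So, with $C_2=l^2(C_1+1)$,
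\[\sum_{j<J}\gamma_j\ge2\sum_{k=1}^lu_k-u_1-3\Theta(J)-C_2\ge3J-3\Theta(J)-C_2.\]
On the other hand, $K^{\sum\gamma_j}=P_0/P_J\ll P/D$. By \eqref{eq:cubes}, the cubes of generation $J$ that meet $Y$ have total volume
\[\ll K^{C_1-\Theta(J)}\ll K^{C_1+C_2}\varrho\,(P/D)^{1/3}.\]
Let $Z''$ be the union of all such $Y$. The constants $C_1,C_2$ do not depend on $J$, so we may take $J>2(C_1+C_2)/\varepsilon$. Summing over the types completes the proof.
\end{proof}

\subsection{The content of one dyadic block}
Suppose now that $f_1(x)=x_1$. Let $0<\psi_1\le\dots\le\psi_n\le1$ be real numbers and let $0<\sigma<1/4$. Put
\[E=\{x\in B:\|qf_i(x)\|<\psi_i\ (1\le i\le n)\text{ for some integer }q\in[Q,2Q)\},\]
\[\delta=\psi_1/Q,\qquad r=(\psi_2/Q)^{1/2}.\]
For $x\in B$, let $D(x)\ge1$ be the cardinality of
\[\cd(x)=\Big\{a\in\Z^{n+1}:|F_a(x)|\le\frac1Q,\ |\nabla F_a(x)|\le\frac1{Qr},\ |a_i|\le\frac1{\psi_i}\ (1\le i\le n)\Big\}.\]

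\begin{lem}\label{l:fourier}
For every $x\in B$,
\[\hc^{d-\sigma}\big(E\cap B(x,2r)\big)\ll r^d\,\delta^{-\sigma}Q\psi_1\cdots\psi_n\,D(x).\]
\end{lem}

\begin{proof}
Let $E'$ be the $\delta$-neighbourhood of $E\cap B(x,2r)$. Covering by balls of radius $\delta$ bounds the content by $O(\delta^{-\sigma}\lm^d(E'))$.

Each $x'\in E'$ satisfies $\|qf_i(x')\|\ll\psi_i$ for all $i$ and some $q\in[Q,2Q)$. Write $x'=x+z/q$, so that $|z|\le6Qr$. Then
\[qf_i(x')=qf_i(x)+\nabla f_i(x)\cdot z+O(\psi_2),\]
and there is no error term when $i=1$.

Let $w\ge0$ be an even Schwartz function with $w\ge1$ on $[-C,C]$, where $C$ is large, and with $\widehat w$ supported in $[-1,1]$. Then
\[\lm^d(E')\ll Q^{-d}\sum_{q\in\Z}\sum_{p\in\Z^n}\int_{\R^d}w\Big(\frac qQ\Big)\prod_{j=1}^dw\Big(\frac{z_j}{Qr}\Big)\prod_{i=1}^nw\Big(\frac{qf_i(x)+\nabla f_i(x)\cdot z-p_i}{\psi_i}\Big)\,dz.\]
By Poisson summation in $p$ and $q$, the right-hand side equals
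\[r^dQ\psi_1\cdots\psi_n\sum_{a\in\Z^{n+1}}\widehat w\big(QF_a(x)\big)\prod_{j=1}^d\widehat w\big(Qr\,\partial_jF_a(x)\big)\prod_{i=1}^n\widehat w(\psi_ia_i).\]
Only $a\in\cd(x)$ contribute, and each contributes $O(1)$.
\end{proof}

\begin{prop}\label{p:block}
There is $c>0$ such that, uniformly in $\psi_1,\dots,\psi_n$,
\[\hc^{d-\sigma}(E)\ll Q\psi_1\cdots\psi_n(Q/\psi_1)^\sigma+Q^{-c}.\]
\end{prop}

\begin{proof}
If $\psi_2<Q^{-3/4}$, replace $(\psi_i)$ by the larger tuple $(Q^{-3/4},Q^{-3/4},1,\dots,1)$. For that tuple the first term of the bound is $Q^{7\sigma/4-1/2}\le Q^{-1/16}$. So we may assume $T:=1/\psi_2\le Q^{3/4}$. Then
\[\frac1{Qr}=Tr\le Q^{-1/8}.\]

The set $\{D(x)=1\}$ is covered by $O(r^{-d})$ balls $B(x,2r)$ centred in it. By Lemma \ref{l:fourier}, its intersection with $E$ accounts for the first term.

Suppose $D(x)\ge2$. Every $a\in\cd(x)$ has $|a_i|\le T$ for $i\ge2$. Since $\partial_1F_a(x)=a_1+O(T)$, we get $|a_1|\ll T$, and then $|a_0|\ll T$. Sort the points $x$ according to the powers of two $D$ and $H$ with
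\[D\le D(x)<2D,\qquad H/2<\max_{a\in\cd(x)}|a|\le H.\]
Here $1\le H\le C_3T$ for a constant $C_3\ge1$, and there are $O(\log^2Q)$ classes. For each class, apply Proposition \ref{p:tangent} with
\[\Gamma=H^{-1}\Z^{n+1},\qquad\Pi=\{a:|a|\le1,\ |a_i|\le(H\psi_i)^{-1}\ (i\ge3)\},\qquad\varrho=C_3Tr/H.\]
We have $Q^{-1}\le r\le\varrho\le Q^{-1/9}$ and $1/(QH)=Tr^2/H\le\varrho^2$. Thus $H^{-1}\cd(x)\subset\ca(x)$ for $x$ in the class, and the class lies in $Z$. Also
\[P\ll H^3(\psi_3\cdots\psi_n)^{-1}\ll T^{n+1},\]
so $P\le Q^{n+1}$.

Since $\sigma<1/3$, the $(d-\sigma)$-dimensional content of $Z'$ is at most a negative power of $Q$. The rest of the class is covered by balls $B(x,2r)$, centred in the class, of total volume $O(v)$, where
\[v=Q^\varepsilon\,Tr\,(D\psi_3\cdots\psi_n)^{-1/3}.\]
We may use these balls as a cover, or we may apply Lemma \ref{l:fourier} in each of them. The content of this part of $E$ is therefore
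\begin{align*}
&\ll v\min\big(r^{-\sigma},\ \delta^{-\sigma}Q\psi_1\cdots\psi_nD\big)\\
&\le v\,r^{-2\sigma/3}\big(\delta^{-\sigma}Q\psi_1\cdots\psi_nD\big)^{1/3}
=Q^\varepsilon\,\frac{r^{-2\sigma/3}}{Qr}\big(Q^3r^2\delta^{1-\sigma}\big)^{1/3}.
\end{align*}
As $\delta\le r^2$, this is at most $Q^\varepsilon r^{(1-4\sigma)/3}\le Q^{\varepsilon-(1-4\sigma)/6}$. Take $\varepsilon=(1-4\sigma)/12$ and sum over the classes.
\end{proof}

\subsection{Completing the proof}\label{ss:complete}
Let $s=d-\sigma$ with $0<\sigma<1/4$. Let $\cm_0$ be the set of points of $\cm$ at which the differential of some coordinate function $y_i|_\cm$ vanishes. In a chart $f$, nondegeneracy shows that each such point lies in a hypersurface $\{\partial^\beta f_i=0,\ \nabla\partial^\beta f_i\ne0\}$ for some multi-index $\beta$. Hence $\hs^s(\cm_0)=0$.

Near a point of $\cm\setminus\cm_0$ there is, for each $i$, a chart in which $y_i=x_1$. Apply Proposition \ref{p:block} in the chart belonging to the smallest $\psi_i$, after permuting the coordinates. It follows that the point has a neighbourhood $\Omega$ in $\cm$ such that, for all large $Q$ and all $(\psi_i)\in(0,1]^n$,
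\begin{equation}\label{eq:block}
\hc^s\Big(\bigcup_{Q\le q<2Q}\{y\in\Omega:\|qy_i\|<\psi_i\ (1\le i\le n)\}\Big)\ll\frac{Q^{1+\sigma}\psi_1\cdots\psi_n}{(\min_i\psi_i)^\sigma}+Q^{-c}.
\end{equation}

Take $Q=2^k$ and $\psi_i=\psi_i(Q)$. The function $\psi_1(q)\cdots\psi_n(q)(\min_i\psi_i(q))^{-\sigma}$ is non-increasing. So if \eqref{eq:series} converges, the right-hand side of \eqref{eq:block} is summable in $k$ by Cauchy condensation. Then \eqref{eq:BC} gives $\hs^s(\Omega\cap W(\Psi))=0$. Countably many such $\Omega$ cover $\cm\setminus\cm_0$, which proves the convergence part.\qed

\section{Proof of Theorem \ref{t:weighted}: Divergence part}\label{s:div}

Sections \ref{ss:reduction} and \ref{ss:boxes} apply to any $0<s<d$ with $\Sigma_s(\Psi)=\infty$. They will be used again for Theorem \ref{t:hyper}. From now on $Q=2^k$.

\subsection{A reduction argument}\label{ss:reduction}
By Cauchy condensation, $\sum_kQ^{n+1}\varphi^{s+m}(\Psi(Q)/Q)=\infty$. After permuting the coordinates, we can find $\cn\subset\N$ on which this series still diverges and such that
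\begin{equation}\label{eq:order}
\psi_1(Q)\le\dots\le\psi_n(Q),\qquad Q^{n+1}\varphi^{s+m}\big(\Psi(Q)/Q\big)\ge k^{-2}\qquad(k\in\cn).
\end{equation}
All indices $k$ below lie in $\cn$.

Suppose that a piece of $\cm$ is a graph $f(x)=(x,f_{d+1}(x),\dots,f_n(x))$ over a neighbourhood of a closed cube $2B$, where $B$ is the concentric cube of half the size. Put
\[\cR_k=\big\{p/q\in2B:p\in\Z^d,\ \sqrt Q\le q\le Q,\ \|qf_j(p/q)\|<\psi_j(Q)/2\ (j>d)\big\},\]
\[N_k=Q^{d+1}\prod_{j>d}\psi_j(Q),\qquad b_{k,i}=c_0\psi_i(Q)/Q\quad(1\le i\le d).\]
Let $c_0\in(0,1)$ be small in terms of the Lipschitz constant of $f$. By \eqref{eq:order}, if $p/q\in\cR_k$ and $x\in B\cap R(p/q,b_k)$, then $\|qf_i(x)\|<\psi_i(Q)\le\psi_i(q)$ for all $i$. Thus $f$ maps
\[W^*=B\cap\limsup_{k\to\infty}\bigcup_{z\in\cR_k}R(z,b_k)\]
into $\cm\cap W(\Psi)$, and it suffices to show $\hs^s(W^*)=\infty$. We have $N_k\varphi^s(b_k)=c_0^sQ^{n+1}\varphi^{s+m}(\Psi(Q)/Q)$. Therefore
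\begin{equation}\label{eq:data}
\sum_kN_k\varphi^s(b_k)=\infty,\qquad b_{k',i}\le2^{k-k'}b_{k,i}\quad(k<k').
\end{equation}

\begin{defn}
Let $\rho_k\in(0,\infty)^d$. The system $(\cR_k)$ is ubiquitous for $(\rho_k)$ if for every $\eta>0$ there is $C$ such that, for all large $k$,
\[\lm^d\Big(B\setminus\bigcup_{z\in\cR_k}R(z,C\rho_k)\Big)<\eta.\]
\end{defn}

\subsection{From boxes to balls}\label{ss:boxes}
When $s<d-1$, a box $R(z,b_k)$ can be too long to fit in a ball whose volume equals its content. Following \cite[\S4]{He24}, we keep the long sides and raise only the short ones to a common length $\omega_k$. The Lebesgue measure step below is a variant of an argument of Kleinbock and Wang \cite{KW23}.

\begin{prop}\label{p:transfer}
Suppose that $N_k\to\infty$. Suppose also that $(\cR_k)$ is ubiquitous for every sequence of the form $\rho_{k,i}=\max(t_k,b_{k,i})$ with $\prod_i\rho_{k,i}\ge1/N_k$. Then $\hs^s(W^*)=\infty$.
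\end{prop}

\begin{proof}
\textbf{Step 1: the enlarged boxes.} Let $h=d+1-\lceil s\rceil$ and $\beta=s-d+h$, so that $0<\beta<h$. The sides $b_{k,i}$ are non-decreasing in $i$, so $\varphi^s(b_k)=b_{k,h}^\beta\prod_{i>h}b_{k,i}$. Define $\omega_k>0$ by
\begin{equation}\label{eq:omega}
\omega_k^h\prod_{i>h}\max(1,\omega_k/b_{k,i})=b_{k,h}^\beta.
\end{equation}
The left-hand side increases with $\omega_k$, and it equals $b_{k,h}^h\le b_{k,h}^\beta$ when $\omega_k=b_{k,h}$. Hence $\omega_k\ge b_{k,h}$. Put $\ell_{k,i}=\max(\omega_k,b_{k,i})$. Then
\[\prod_i\ell_{k,i}=\varphi^s(b_k).\]

Let $\gamma=\beta/h$ and $k<k'$. In the equation \eqref{eq:omega} for $k'$, substitute $2^{\gamma(k-k')}\omega_k$ for $\omega_{k'}$. By \eqref{eq:data}, the left-hand side becomes at least the right-hand side. So $\omega_{k'}\le2^{\gamma(k-k')}\omega_k$, and
\begin{equation}\label{eq:decay}
\ell_{k',i}\le2^{\gamma(k-k')}\ell_{k,i}.
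\end{equation}

\medskip
\noindent\textbf{Step 2: full measure.} We claim that the set
\[A=B\setminus\limsup_{k\to\infty}\bigcup_{z\in\cR_k}R(z,\ell_k)\]
is null. Suppose not, and put $\eta=\lm^d(A)/4$. Let $t_k\ge\omega_k$ be minimal such that the numbers $\rho_{k,i}=\max(t_k,b_{k,i})$ have product at least $1/N_k$. Then $\rho_k\to0$, $\rho_{k,i}\ge\ell_{k,i}$, and
\[w_k:=\prod_i\frac{\ell_{k,i}}{\rho_{k,i}}=\min\big(1,N_k\varphi^s(b_k)\big).\]
Hence $\sum w_k=\infty$.

Take $C$ from the ubiquity hypothesis. Choose a maximal subset $\cR_k'\subset\cR_k$ for which the boxes $R(z,\rho_k)$ are disjoint. For large $k$, the boxes $R(z,(C+2)\rho_k)$ with $z\in\cR_k'$ cover $B$ up to measure $\eta$.

Let $0<\eta'<\eta$, and let $O\subset B$ be a finite union of open cubes with $\lm^d(O\triangle A)<\eta'$. Let $E_k$ be the union of the boxes $R(z,\ell_k)$ over those $z\in\cR_k'$ for which $R(z,(C+2)\rho_k)\subset O$. For large $k$ these larger boxes cover a set of measure at least $\eta$. So $\lm^d(E_k)\asymp w_k$, with constants independent of $\eta'$.

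Let $k<k'$. By disjointness, a box of $E_k$ meets $\ll\prod_i(1+\ell_{k,i}/\rho_{k',i})$ boxes of $E_{k'}$. With \eqref{eq:decay} this gives
\[\lm^d(E_k\cap E_{k'})\ll\lm^d(E_k)\prod_i\Big(\frac{\ell_{k',i}}{\ell_{k,i}}+\frac{\ell_{k',i}}{\rho_{k',i}}\Big)\ll w_k\big(w_{k'}+2^{\gamma(k-k')}\big).\]
The Chung--Erd\H os inequality now shows that $\lm^d(\limsup E_k)\ge c_1>0$, with $c_1$ independent of $\eta'$. But $\limsup E_k\subset O\setminus A$, which has measure less than $\eta'$. Taking $\eta'<c_1$ gives a contradiction.

\medskip
\noindent\textbf{Step 3: content.} Cover each $R(z,\ell_k)$ by finitely many open balls $B(y,\omega_k)$, where $y\in R(z,b_k)$ and $y_i=z_i$ whenever $b_{k,i}\le\omega_k$. Discard the balls not contained in $B$. By Step 2, the $\limsup$ set of the remaining balls has full measure in $B$.

The open set $B(y,\omega_k)\cap R(z,b_k)$ contains a box with side lengths $\min(\omega_k,b_{k,i})$. By \eqref{eq:box} and \eqref{eq:omega},
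\[\hc^s\big(B(y,\omega_k)\cap R(z,b_k)\big)\gg b_{k,h}^\beta\prod_{i>h}\min(\omega_k,b_{k,i})=\omega_k^d.\]
Theorem \ref{t:MTP} gives $\hs^s(W^*)=\infty$.
\end{proof}

\subsection{Completing the proof}
Let $d-1/2<s<d$ and $\Sigma_s(\Psi)=\infty$.

\medskip
\noindent\textbf{Case 1:} $d=1$. We derive ubiquity from Theorem \ref{t:BKM}, as is done for equal weights in \cite{BVVZ21}. By nondegeneracy, some arc of $\cm$ is a graph over the first coordinate, so Section \ref{ss:reduction} applies. Take $B$ small enough for Theorem \ref{t:BKM}, and write $\psi_i=\psi_i(Q)$.

By \eqref{eq:order}, $N_k\ge k^{-2}(Q/\psi_1)^s$. Since $s>1/2$,
\begin{equation}\label{eq:linear}
N_k\to\infty\qquad\text{and}\qquad QN_k^{-2}=o(\psi_1).
\end{equation}
In view of Proposition \ref{p:transfer}, it is enough to prove ubiquity for $\rho_k=1/N_k$.

Let $\rho=C/N_k$, where $C$ is large. For $x\in B$ consider the following linear forms in $(q,p)\in\R\times\R^n$:
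\[L_1=p_1-qx,\qquad L_j=p_j-qf_j(x)-f_j'(x)L_1\quad(2\le j\le n).\]
Let $\ck_x$ be the body given by $|q|\le Q/4$, $|L_1|\le Q\rho$ and $|L_j|\le\psi_j/4$ for $j\ge2$. We have the identity
\[a_0q+\sum_{i=1}^na_ip_i=F_a(x)q+F_a'(x)L_1+\sum_{j=2}^na_jL_j.\]
So by (G3), every translate of $\ck_x$ meets $\Z^{n+1}$, unless some non-zero $a\in\Z^{n+1}$ satisfies
\[|F_a(x)|<\frac{C_4}{Q}=:\delta,\qquad|F_a'(x)|<\frac{C_4}{Q\rho}=:\kappa,\qquad|a_j|<\frac{C_4}{\psi_j}=:T_j\quad(j\ge2),\]
where $C_4\ge1$ depends only on $n$.

Such an $a$ has $(a_1,\dots,a_n)\ne0$, because $\delta<1$. It also has $|a_1|<T_1$, where $T_1$ is a large multiple of $\kappa+T_2$. Then $T_1=\max_iT_i$ and $\delta\kappa T_2\cdots T_n=C_4^{n+1}/C$. By Theorem \ref{t:BKM}, the exceptional $x$ have measure less than $\eta$ once $C$ and $k$ are large.

For any other $x$, take an integer point $(q,p)$ in $\frac{3Q}{4}(1,f(x))+\ck_x$. Then $Q/2\le q\le Q$ and $|x-p_1/q|\le2\rho$. By Taylor's formula and \eqref{eq:linear},
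\[|qf_j(p_1/q)-p_j|\le\psi_j/4+O(Q\rho^2)<\psi_j/2\qquad(j\ge2)\]
for large $k$. So $p_1/q\in\cR_k$, and ubiquity follows.

\medskip
\noindent\textbf{Case 2:} $d\ge2$. We use a form of Sprind\v zuk's fibering argument. Let $f$ be a chart whose derivatives of order at most $l$ at $0$ span $\R^n$. Put
\[e_i=(l+1)^d+(l+1)^{i-1},\qquad g(t)=(t^{e_1},\dots,t^{e_d}).\]
Under the substitution $x=g(t)$, distinct monomials of degree at most $l$ become distinct powers of $t$, with exponents below $(l+1)^{d+1}$. Monomials of higher degree are $O(|t|^{(l+1)^{d+1}})$. Hence for $a\ne0$ the function $F_a\circ g$ vanishes at $0$ to order less than $(l+1)^{d+1}$. That is, $f\circ g$ is nondegenerate at $0$.

Nondegeneracy is an open condition. So the curves $t\mapsto f(g(t)+(0,x'))$ are nondegenerate for all small $t$ and $x'\in\R^{d-1}$. For $t>0$ the map $(t,x')\mapsto g(t)+(0,x')$ is a diffeomorphism onto its image, so these curves foliate an open piece of $\cm$.

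The series \eqref{eq:series} depends on $d$ and $s$ only through $\sigma=d-s$. By Case 1, each curve meets $W(\Psi)$ in a set of infinite $\hs^{1-\sigma}$-measure. Lemma \ref{l:slice} gives $\hs^s(\cm\cap W(\Psi))=\infty$.\qed

\section{Proof of Theorem \ref{t:hyper}}\label{s:hyper}

Here $d=n-1$. Near each of its points, $\cm$ is a graph with non-zero Hessian determinant over each of the $n$ coordinate hyperplanes. We work in a neighbourhood so small that Theorem \ref{t:huang} applies to all $n$ graphs.

\subsection{Convergence part}
Fix $Q=2^k$. Relabel the coordinates so that $\psi_n(Q)$ is the largest of the $\psi_i(Q)$, and write $\cm$ as $y_n=f_n(x)$.

Suppose that $\|qy_i\|<\psi_i(q)$ for all $i$, where $Q\le q<2Q$. Then there is $p\in\Z^d$ with $|x_i-p_i/q|<\psi_i(Q)/Q$ for $i\le d$ and $\|qf_n(p/q)\|\ll\psi_n(Q)$. By Theorem \ref{t:huang} and $\psi_n(Q)\ge Q^{-1+\varepsilon}$, there are $O(\psi_n(Q)Q^n)$ such pairs $(q,p)$. By \eqref{eq:box}, these points $y$ form a set of content
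\[\ll\psi_n(Q)Q^n\varphi^s\big(\psi_1(Q)/Q,\dots,\psi_d(Q)/Q\big)=Q^{n+1}\varphi^{s+1}\big(\Psi(Q)/Q\big).\]
This is summable in $k$ when $\Sigma_s(\Psi)<\infty$, and \eqref{eq:BC} applies.

\subsection{Divergence part}
We use the notation of Section \ref{ss:reduction} and write $\psi_n=\psi_n(Q)$. Then $N_k=Q^n\psi_n\ge Q^{d+\varepsilon}$. We check the ubiquity hypothesis of Proposition \ref{p:transfer} by combining Minkowski's theorem with an upper bound for rational points, as in \cite{BDV07}.

Let $\rho_{k,i}=\max(t_k,b_{k,i})$ have product at least $1/N_k$. The numbers $\min(\rho_{k,i},1/Q)$ also have product at least $1/N_k$: they all equal $1/Q$ if $t_k\ge1/Q$, and they equal $\rho_{k,i}$ otherwise. So we can choose $0<\xi_i\le\min(Q\rho_{k,i},1)$ with $\prod_i\xi_i=1/(Q\psi_n)\le Q^{-\varepsilon}$. Multiply the smallest $\xi_i$ by $4$. For large $k$ we then have
\[\xi_i\le1,\qquad\xi_i\le4Q\rho_{k,i},\qquad\xi_1\cdots\xi_d=\frac{4}{Q\psi_n}.\]

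By Minkowski's linear forms theorem, for each $x\in B$ there is a non-zero $(q,p,p_n)\in\Z\times\Z^d\times\Z$ with $0\le q\le Q$ and
\[|qx_i-p_i|<\xi_i\quad(1\le i\le d),\qquad|qf_n(x)+\nabla f_n(x)\cdot(p-qx)-p_n|<\psi_n/4.\]
If $q=0$, then $p=0$ and $p_n=0$. Hence $q\ge1$.

Fix $q_0$ so large that $p/q\in2B$ whenever $q\ge q_0$. The points $x$ with $q<q_0$ have measure $O(Q^{-\varepsilon})$. For $q\ge q_0$, Taylor's formula gives
\begin{equation}\label{eq:near}
\|qf_n(p/q)\|<\psi_n/4+O(1/q).
\end{equation}
By Theorem \ref{t:huang}, the points $x$ with $q\ge q_0$ and $S\le q<2S$ have measure
\[\ll\big(\psi_nS^n+S^{n-1+\varepsilon/2}\big)\frac{S^{-d}}{Q\psi_n}\le\frac SQ+S^{\varepsilon/2}Q^{-\varepsilon}.\]
Summing over dyadic $S$, the points with $q\le Q/C$ have measure $O(1/C+Q^{-\varepsilon/2})$. This is less than $\eta$ for large $C$ and $k$.

For every other $x$, and $k$ large, \eqref{eq:near} shows that $p/q\in\cR_k$, and we have $|x_i-p_i/q|<4C\rho_{k,i}$. So $(\cR_k)$ is ubiquitous for $(\rho_k)$, and Proposition \ref{p:transfer} completes the proof.\qed

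\section{Proof of Theorem \ref{t:mult}}\label{s:mult}

\subsection{Convergence part}
We decompose the hyperbolic region into boxes. The observation that no logarithm is lost in the resulting sum is due to Hussain and Simmons \cite{HS18}.

Since $\sum_qq^{\sigma-2(1-\sigma)}<\infty$, we may assume $\psi(q)\ge q^{-2}$. Let $\Omega$ be as in Section \ref{ss:complete}, let $Q=2^k$, and write $\psi=\psi(Q)$.

Suppose that $y\in\Omega$ and $\prod_i\|qy_i\|<\psi$ for some $q\in[Q,2Q)$. Let $\psi_i$ be the least power of $2$ with $\psi_i>\|qy_i\|$ and $\psi_i\ge\psi$. Then $\psi_i\le1$ and $\prod_i\psi_i\le2^n\psi$. After repeatedly doubling some of the $\psi_i<1$ if necessary, we have
\[\psi\le\psi_i\le1,\qquad\psi\le\psi_1\cdots\psi_n\le2^n\psi.\]
There are $O(\log^nQ)$ such tuples of powers of $2$.

If $2^j\psi\le\min_i\psi_i<2^{j+1}\psi$, the other entries have product at least $2^{-j-1}$. So there are $O((j+2)^{n-1})$ tuples for each $j\ge0$. By \eqref{eq:block}, the set of all the points $y$ under consideration has $s$-dimensional content
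\[\ll Q^{1+\sigma}\psi\sum_{j\ge0}\frac{(j+2)^{n-1}}{(2^j\psi)^{\sigma}}+Q^{-c}\log^nQ\ll Q^{1+\sigma}\psi(Q)^{1-\sigma}+Q^{-c/2}.\]
This is summable in $k$ if $\sum_qq^\sigma\psi(q)^{1-\sigma}<\infty$. By \eqref{eq:BC}, $\hs^s(\Omega\cap W^\times(\psi))=0$. Since $\hs^s(\cm_0)=0$, the convergence part follows.

\subsection{Divergence part}
This is the slicing argument of \cite{BV07}. Near a point of $\cm\setminus\cm_0$, take a chart $f$ on a cube with $f_1(x)=x_1$. If $\|qx_1\|<\psi(q)$ for infinitely many $q$, then $f(x)\in W^\times(\psi)$.

Suppose that $\sum_qq^\sigma\psi(q)^{1-\sigma}=\sum_qq(\psi(q)/q)^{1-\sigma}$ diverges. By Theorem \ref{t:jarnik} with $n=1$, the set of such $x_1$ has infinite $\hs^{1-\sigma}$-measure in every interval. This settles the case $d=1$, and Lemma \ref{l:slice} settles $d\ge2$.\qed

\end{document}
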